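\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=(\arabic*),leftmargin=*}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Om}{\widehat\Omega}
\newcommand{\tU}{\widetilde U}
\newcommand{\sX}{\mathscr X}
\newcommand{\sL}{\mathscr L}
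\newcommand{\sS}{\mathscr S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}

\title[Rigidity from metabelian extensions of congruence quotients]{Cusped hyperbolic 3-manifolds are determined by metabelian extensions of their congruence quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a cusped finite-volume hyperbolic 3-manifold is determined, among finite-volume hyperbolic 3-manifolds, by those finite quotients of its fundamental group which, modulo a metabelian normal subgroup, embed in a product of groups $\SL_2(\Z/n)$. In particular, the only non-abelian composition factors needed for profinite rigidity are the groups $\PSL_2(\F_p)$. No finite list of non-abelian simple groups suffices. The proof uses Dehn filling, Eisenstein series and $K_3$ of number fields, and is independent of virtual specialness and virtual fibering.
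\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The finite quotients of a 3-manifold group are the deck groups of the finite regular covers. Taken all together, they are now known to determine a finite-volume hyperbolic 3-manifold. This paper asks which of them are needed.

\begin{definition}
Let $\sX$ be a class of finite groups closed under subgroups and finite direct products. For a finitely generated group $\Gamma$, let $\mathcal C_\sX(\Gamma)$ be the set of isomorphism classes of quotients of $\Gamma$ that lie in $\sX$. The \emph{pro-$\sX$ completion} of $\Gamma$ is
\[
\widehat\Gamma^{\sX}=\varprojlim_{\Gamma/K\in\sX}\Gamma/K .
\]
\end{definition}

\begin{convention}
Hyperbolic 3-manifolds are connected, oriented, complete and of finite volume. A cusped one is identified with its compact core. Isometries may reverse orientation.
\end{convention}

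The class of all finite groups has been studied extensively. Wilton--Zalesskii \cite{WZ17} showed that the profinite completion recognises hyperbolicity of a closed 3-manifold, and Liu \cite{Liu23} showed that it determines a hyperbolic 3-manifold up to finite ambiguity. The first rigid examples appeared in \cite{BR20,BMRS20}. In the cusped case, Xu \cite[Theorem A]{Xu24} proved that a profinite isomorphism matches the boundary slopes so that corresponding Dehn fillings are profinitely isomorphic. He deduced rigidity for several infinite families from their exceptional fillings, and further families were treated in \cite{CWX26}.

Recently, Xu \cite{Xu26} proved that all lattices in $\PSL_2(\CC)$ are distinguished from each other by their profinite completions, and that $\mathrm{Out}(\widehat\Gamma)\cong\mathrm{Out}(\Gamma)$; see also Hou \cite{Hou26}. These arguments pass to covers supplied by the work of Agol and Wise \cite{Ago13,Wis21}, and they put no restriction on the finite groups involved.

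\subsection{Rigidity from a small class of finite groups}

The finite quotients that come directly from the geometry are the reductions of representations into $\SL_2$. We show that, in the cusped case, two abelian steps above these are enough.

\begin{definition}
Let $\sL$ be the class of subgroups of finite direct products of groups $\SL_2(\Z/n)$. Let $\sS$ be the class of finite groups $Q$ having a metabelian normal subgroup $R$ with $Q/R\in\sL$.
\end{definition}

\begin{mainthm}\label{A}
Let $M$ and $N$ be hyperbolic 3-manifolds, with $M$ cusped. If $\mathcal C_\sS(\pi_1M)=\mathcal C_\sS(\pi_1N)$, then $M$ and $N$ are isometric.
\end{mainthm}

Thus the hypothesis of \cite[Theorem A]{Xu24} can be restricted to quotients in $\sS$, and the corresponding Dehn fillings are then homeomorphic. Nothing is assumed about fibering, homology or arithmeticity. By Dickson's list of subgroups of $\SL_2(\F_p)$, every non-abelian composition factor of a group in $\sS$ is $\PSL_2(\F_p)$ for some prime $p$. We also describe the isomorphisms between completions.

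\begin{mainthm}\label{B}
Let $M,N$ be hyperbolic 3-manifolds with $M$ cusped, and put $\Gamma=\pi_1M$, $\Delta=\pi_1N$.
\begin{enumerate}
\item For any isomorphism $\widehat\Gamma^\sS\to\widehat\Delta^\sS$, the resulting isomorphism $\widehat\Gamma^\sL\to\widehat\Delta^\sL$ is induced by an isometry $M\to N$, up to an inner automorphism.
\item Suppose $\sX$ is closed under subgroups, quotients and extensions, and contains $\PSL_2(\F_p)$ for every prime $p$. Then any isomorphism $\widehat\Gamma^\sX\to\widehat\Delta^\sX$ is induced by an isometry, up to an inner automorphism.
\end{enumerate}
\end{mainthm}

When $\sX$ consists of all finite groups, (2) is the theorem of \cite{Xu26} for cusped manifolds. Our proof uses neither that theorem nor \cite{Ago13,Wis21}. Statement (1) has the same shape as the $m$-step solvable anabelian theorem of Sa\"idi--Tamagawa for number fields \cite{ST22}.

\subsection{Application to knot complements}

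Riley \cite{Ril71} distinguished the Kinoshita--Terasaka knot from the Conway knot by the homology of covers associated with representations onto $\PSL_2(\F_7)$. By Theorem~\ref{A} and the Gordon--Luecke theorem \cite{GL89}, quotients of a similar kind, taken one abelian step further, always suffice.

\begin{corollary}
A hyperbolic knot $K\subset S^3$ is determined among hyperbolic knots, up to mirror image, by $\mathcal C_\sS(\pi_1(S^3\setminus K))$.
\end{corollary}

Even for knots, infinitely many simple groups have to be allowed.

\begin{proposition}\label{sharp}
Let $\mathcal T$ be a finite set of non-abelian finite simple groups. There are infinitely many hyperbolic knots with the following property: a finite quotient of the knot group is cyclic if all its non-abelian composition factors lie in $\mathcal T$.
\end{proposition}

\begin{remark}
We do not know whether ``metabelian'' can be replaced by ``abelian'', or whether $N$ can be an arbitrary compact 3-manifold. The method depends on cusps, and says nothing when $M$ and $N$ are both closed.
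\end{remark}

\subsection*{Structure of the paper}

Section~\ref{S2} reduces both theorems to a statement about two dense subgroups of one profinite group.

Section~\ref{S3} shows that $\pi_1M$ can be recovered from the profinite orbits of pairs of cusps. Reducing holonomies of Dehn fillings modulo primes is a device that we take from the work of Hamilton--Wilton--Zalesskii on separability \cite{HWZ13}.

Section~\ref{S4} computes the boundary values of Eisenstein classes, which are sums over pairs of cusps. These classes go back to Harder \cite{Har75}; see \cite{LW21} for general Kleinian groups. A related reconstruction of the parabolic elements of a lattice, starting from quantum invariants, appears in \cite{Q26}.

Section~\ref{S5} matches the cusps and the fundamental classes of the two manifolds, and Section~\ref{S6} matches their holonomies. The plan of transporting a holonomy and then applying volume rigidity is due to Liu \cite{Liu21}, who assumed a conjecture on $p$-adic regulators. We use instead the detection of $K_3$ by finite fields, as in Calegari--Garoufalidis--Zagier \cite{CGZ23}.

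Section~\ref{S7} completes the proofs.

\section{Preliminaries}\label{S2}

Throughout, $\Gamma=\pi_1M$ and $\Delta=\pi_1N$, where $M,N$ are hyperbolic and $M$ is cusped. Homomorphisms and (co)homology of profinite groups are continuous.

\subsection{Abelian layers}

Let $\Gamma\to G$ be a homomorphism to a profinite group with dense image. For an open subgroup $U$, let $\Gamma_U$ be its preimage and $M_U$ the corresponding cover. Fix a prime $p$, put $G_0=G$, and define inductively
\[
G_{k+1}=\varprojlim_{U,\,r}\ \Gamma\big/[\Gamma_U,\Gamma_U]\,\Gamma_U^{p^r},
\]
where $U$ runs over the open normal subgroups of $G_k$ and $r\ge1$. The kernel of $G_{k+1}\to G_k$ is $\varprojlim H_1(\Gamma_U;\Z_p)$. We call $G_2\to G_1\to G$ the \emph{$p$-tower} of $\Gamma$ over $G$. For $U$ open in $G_k$, we write $\tU$ for its preimage in $G_{k+1}$.

\begin{lemma}\label{extend}
Let $U$ be open in $G_k$.
\begin{enumerate}
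\item A homomorphism from $\Gamma_U$ to a finite group extends to $\tU$ if it maps $\Gamma_{U'}$ onto an abelian $p$-group for some open $U'\le U$.
\item If $W$ is a finite-dimensional $\Q_p$-representation of $U$, every $1$-cocycle $\Gamma_U\to W$ extends uniquely to $\tU$. Hence $H^1(\Gamma_U;W)=H^1(\tU;W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), shrink $U'$ to be normal in $G_k$ and use the definition. In (2), the cocycle takes values in an invariant lattice $L$, since $\Gamma_U$ is finitely generated. Apply (1) to the associated affine actions on $L/p^rL$.
\end{proof}

\begin{definition}
A \emph{common base} is a profinite group $G$, with homomorphisms $\Gamma\to G\leftarrow\Delta$ of dense image, such that for every prime $p$:
\begin{enumerate}
\item every homomorphism from $\Gamma$ or $\Delta$ to $\SL_2(\Z_p)$ extends to $G$;
\item the $p$-towers of $\Gamma$ and $\Delta$ are isomorphic over $G$.
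\end{enumerate}
We always identify the two $p$-towers.
\end{definition}

\begin{theorem}\label{main}
If $G$ is a common base, then $\Gamma$ and $\Delta$ embed in $G$ as conjugate subgroups.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}, assuming Theorem~\ref{main}]
For Theorem~\ref{B}(1), identify the two pro-$\sS$ completions with one group $\Pi$. The inverse limit $G$ of the quotients of $\Pi$ in $\sL$ is then both $\widehat\Gamma^\sL$ and $\widehat\Delta^\sL$. For $k=1,2$, the group $G_k$ is the largest quotient of $\Pi$ over $G$ in which $\ker(\Pi\to G)$ becomes a pro-$p$ group of derived length at most $k$. This description is the same for $\Gamma$ and $\Delta$, so $G$ is a common base.

For Theorem~\ref{B}(2), let $G$ be the common pro-$\sX$ completion. The class $\sX$ contains all solvable groups and all $\SL_2(\Z/n)$, and $G_2=G_1=G$. So $G$ is again a common base. In both cases we conclude by Theorem~\ref{main} and Mostow--Prasad rigidity.

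Theorem~\ref{A} follows by the argument of \cite{DFPR82}. Let $\Gamma(n)$ be the intersection of the kernels of all homomorphisms from $\Gamma$ to groups in $\sS$ of order at most $n$. Then $\Gamma/\Gamma(n)$ lies in $\sS$, so it is a quotient of $\Delta$, and hence of $\Delta/\Delta(n)$. By symmetry these two finite groups are isomorphic. The isomorphisms form an inverse system of non-empty finite sets, so $\widehat\Gamma^\sS\cong\widehat\Delta^\sS$.
\end{proof}

From now on $G$ is a fixed common base.

\subsection{Representations}\label{reps}

A representation $\Gamma\to\SL_2(\CC)$ is \emph{geometric} if it maps $\Gamma$ isomorphically onto a lattice in $\PSL_2(\CC)$. Such representations exist \cite{Cul86}, and they can be conjugated into a number field. Let $\langle\ ,\ \rangle$ be the determinant form on the standard representation. Let $V_m$ be its $2m$-th symmetric power, with the invariant symmetric form given by $(u^{2m},v^{2m})=\langle u,v\rangle^{2m}$. We use two facts, valid for any hyperbolic 3-manifold and any geometric representation $\rho$.
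\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} For $m\ge1$, the dimension of $H^1(\Gamma;V_m)$ is the number of cusps \cite{MFP12}.
\item\label{F2} A cocycle $c:\Gamma\to\mathfrak{sl}_2$ with $\tr(c(g)\rho(g))=0$ for all peripheral $g$ is a coboundary \cite{Gar67}, \cite[\S8.8]{Kap01}.
\end{enumerate}

Let $Y\subset\Hom(\Gamma,\SL_2(\CC))$ be the algebraic set of representations whose peripheral traces are all $\pm2$. Call $\sigma\in Y$ \emph{rigid} if its conjugacy class is open in $Y$. A point of $Y$ with the property in \ref{F2} is rigid, because its Zariski tangent space equals that of its orbit. There are finitely many rigid classes, and each contains a point over $\overline\Q$. Choose a set $\mathcal R_\Gamma$ of such representatives, including a geometric one $\rho_M$. Define $\mathcal R_\Delta$ and $\rho_N$ likewise.

Fix a finite Galois extension $E\subset\CC$ of $\Q$ and a multiple $n_0$ of $210$ such that $\OO=\OO_E[1/n_0]$ is a principal ideal domain and all these representations take values in $\SL_2(\OO)$. Enlarging $n_0$, we may assume that $\rho_M$ and $\rho_N$ are irreducible modulo every prime of $\OO$: for each of them, invert a non-zero number $\tr[a,b]-2$.

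A prime $p$ is \emph{good} if $p\nmid n_0$ and $p$ splits completely in $E$. The primes of $\OO$ above $p$ then correspond to the embeddings $j:\OO\to\Z_p$. For each $j$, choose an abstract field embedding $\iota:\Q_p\to\CC$ with $\iota j=\mathrm{id}$. The faithful representations $j\rho_M$ and $j\rho_N$ extend to $G$. In particular, $\Gamma$ and $\Delta$ embed in $G$.

\subsection{Cusps}

Let $\Omega_\Gamma$ be the $\Gamma$-set of parabolic fixed points, and $P_x\cong\Z^2$ the stabiliser of $x$. Put
\[
\Om_\Gamma=\varprojlim_{U}\ \Gamma_U\backslash\Omega_\Gamma=\bigsqcup_{x\in\Gamma\backslash\Omega_\Gamma}G/\overline{P_x},
\]
where $U$ runs over the open subgroups of $G$. The cusps of $M_U$ correspond to $U\backslash\Om_\Gamma$. Since $P_x$ is its own centraliser in $\Gamma$, we have $\Gamma\cap\overline{P_x}=P_x$, so $\Omega_\Gamma$ embeds in $\Om_\Gamma$. The same construction with $G_1$ in place of $G$ gives a $G_1$-space $\Om^1_\Gamma$ over $\Om_\Gamma$. We write $G_x$ and $U_x$ for stabilisers.

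\section{Dehn filling and pairs of cusps}\label{S3}

The aim of this section is to recover $\Gamma$ from the set
\[
\mathcal E_\Gamma=G\cdot(\Omega_\Gamma\times\Omega_\Gamma)\subset\Om_\Gamma\times\Om_\Gamma .
\]

\begin{lemma}\label{kummer}
Let $F$ be a number field, let $\lambda,r_1,r_2\in F^\times$ with $\lambda$ not a root of unity, and let $\nu\in\widehat\Z$. Suppose that $\lambda^\nu\in\{r_1,r_2\}$ in the residue field of all but finitely many degree-one primes of $F$. Then $\nu\in\Z$.
\end{lemma}

\begin{proof}
After raising $\lambda,r_1,r_2$ to a common power, they generate a free abelian group $\Lambda$, which we write additively. By Kummer theory \cite{PS19}, the image $H_n$ of $\Gal(\overline F/F(\mu_n))$ in $\Hom(\Lambda,\mu_n)$ has index dividing a constant $b$ independent of $n$. By Chebotarev's theorem, each $\chi\in H_n$ is the $n$-th power residue symbol at infinitely many degree-one primes. So $\chi$ kills $\nu\lambda-r_1$ or $\nu\lambda-r_2$.

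No group is a union of two proper subgroups, so all of $H_n$ kills one of these elements. Hence $b(\nu\lambda-r_i)\in n\widehat\Lambda$ for some $i$. One $i$ works for infinitely many factorials $n$, and then $\nu\lambda=r_i$ in $\widehat\Lambda$. A non-zero multiple of $\nu$ is therefore an integer. Since $\widehat\Z/\Z$ is torsion-free, $\nu\in\Z$.
\end{proof}

\begin{proposition}\label{triangle}
Let $x\in\Omega_\Gamma$ and $y,u\in\Omega_\Gamma\setminus\{x\}$. Let $g$ belong to the profinite completion $\widehat{P_x}\cong\widehat\Z^2$, acting through $G$. If $(y,gu)\in\mathcal E_\Gamma$, then $g\in P_x$.
\end{proposition}

\begin{proof}
Choose non-trivial elements $h_v\in P_v$, $v\in\Omega_\Gamma$, equivariantly under conjugation. As the stabilisers are abelian, $v\mapsto h_v$ extends to a $G$-equivariant map $\Om_\Gamma\to G$. So the hypothesis implies that $h_y\,gh_ug^{-1}$ is conjugate in $G$ to some $\gamma\in\Gamma$.

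Fill the cusp of $x$ along a long slope. Let $\sigma:\Gamma\to\SL_2(F)$ come from a geometric representation of the filled manifold, with $F$ a number field. We may assume
\[
\sigma(h)=\diag(\lambda,\lambda^{-1})^{\varphi(h)}\qquad(h\in P_x),
\]
where $\varphi:P_x\to\Z$ is a surjection killing the slope, and $\lambda$ is not a root of unity. The holonomies of long fillings converge to that of $M$ \cite[\S5.8]{Thu}. Hence $\tr\sigma[h_x,h_y]\ne2$ and $\tr\sigma[h_x,h_u]\neq2$. Writing
$\sigma(h_y)=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and
$\sigma(h_u)=\left(\begin{smallmatrix}a'&b'\\c'&d'\end{smallmatrix}\right)$,
we get $bcb'c'\ne0$.

For almost every degree-one prime of $F$, the reduction of $\sigma$ extends to $G$. Taking traces gives, in the residue field,
\[
aa'+dd'+cb'\lambda^{2\varphi(g)}+bc'\lambda^{-2\varphi(g)}=\tr\sigma(\gamma).
\]
Thus $(\lambda^2)^{\varphi(g)}$ is always a root of one fixed quadratic polynomial with non-zero roots. Enlarge $F$ to contain them. Lemma~\ref{kummer} gives $\varphi(g)\in\Z$. Using two different slopes, we find that a non-zero multiple of $g$ lies in $P_x$. Hence $g\in P_x$.
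\end{proof}

\begin{corollary}\label{recover}
\begin{enumerate}
\item The closure of $P_x$ in $G$, and hence in $G_1$, is $\widehat{P_x}\cong\widehat\Z^2$.
\item For distinct $x,y\in\Omega_\Gamma$, we have $\Omega_\Gamma=\{v\in\Om_\Gamma\mid (x,v),(y,v)\in\mathcal E_\Gamma\}$.
\item The setwise stabiliser of $\Omega_\Gamma$ in $G$ is $\Gamma$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By Proposition~\ref{triangle}, the kernel of $\widehat{P_x}\to G$ lies in $P_x$, which embeds.

(2) Suppose $v\neq x$ satisfies the condition. Since $Gx\cap\Omega_\Gamma=\Gamma x$, we can write $(x,v)=g(x,u)$ with $g\in\overline{P_x}$ and $u\in\Omega_\Gamma\setminus\{x\}$. The proposition gives $g\in P_x$, so $v\in\Omega_\Gamma$.

(3) Let $g$ preserve $\Omega_\Gamma$. After multiplying by an element of $\Gamma$, we may assume that $g$ fixes $x$. The proposition again gives $g\in P_x$.
\end{proof}

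\section{Eisenstein classes}\label{S4}

\subsection{Construction and boundary values}

Let $\Gamma$ act on $\CC^2$ through a geometric representation. A \emph{decoration} is an equivariant choice of non-zero vectors $w_x$, $x\in\Omega_\Gamma$, defined up to sign. It determines homomorphisms $z_x:P_x\to\CC$ by
\begin{equation}\label{z}
gv=\pm\bigl(v+z_x(g)\langle w_x,v\rangle w_x\bigr).
\end{equation}
The vectors determine horoballs, and $2\log|\langle w_x,w_y\rangle|$ is the signed distance between two of them. Hence, for each $R$, only finitely many $\Gamma$-orbits of pairs $x\ne y$ have $|\langle w_x,w_y\rangle|\le R$. In particular, these numbers are at least some $\varepsilon>0$.

For distinct orbits $s,t\in\Gamma\backslash\Omega_\Gamma$, put
\[
S_m(t,s)=\sum_{(x,y)\in\Gamma\backslash(t\times s)}\langle w_x,w_y\rangle^{-2m-2}.
\]

\begin{proposition}\label{eis}
Let $m\geq2$. There is a basis $(E_s)_{s\in\Gamma\backslash\Omega_\Gamma}$ of $H^1(\Gamma;V_m)$ with the following properties. Here $c$ is any cocycle representing $E_s$, and $x$ is a point of the orbit $t$.
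\begin{enumerate}
\item For $g\in P_x$, we have $(c(g),w_x^{2m})=\delta_{st}\,z_x(g)$.
\item If $t\ne s$, then $S_m(t,s)$ converges absolutely, and $c|_{P_x}$ is cohomologous to
\[
g\longmapsto-\frac{\pi\,S_m(t,s)}{(2m+1)A_x}\;\overline{z_x(g)}\;w_x^{2m},
\]
where $A_x$ is the area of $\CC/z_x(P_x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w\in\CC^2\setminus\{0\}$ and $q\in\mathbb H^3$. The geodesic from $[w]$ through $q$ ends at a line in $\CC^2$. Let $f_w(q)$ be the vector on that line with $\langle w,f_w(q)\rangle=1$, and set
\[
\omega_w=f_w^{2m}\,\langle df_w,f_w\rangle .
\]
For $w=e_1$, in upper half-space coordinates $(z,h)$, this is $(ze_1+e_2)^{2m}dz$. The construction is $\SL_2(\CC)$-equivariant, so every $\omega_w$ is a closed $V_m$-valued $1$-form. Also $\omega_{\lambda w}=\lambda^{-2m-2}\omega_w$. Thus $\omega_w$ and its derivatives are $O(|w|^{-2m-2})$ on compact sets.

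The lines $[w_y]$ with $|w_y|\le R$ are $\varepsilon R^{-2}$-separated in $\mathbb P^1(\CC)$, so there are $O(1+R^4)$ of them. As $2m+2>4$, the series $\sum_{y\in s}\omega_{w_y}$ converges absolutely and locally uniformly to a closed equivariant form. Let $E_s$ be its class. It is represented by the cocycle whose value at $g$ is the integral from a base point $o$ to $go$.

Conjugate so that $w_x=e_1$, and restrict to the torus $T=\{h=1\}/P_x$. The space $V_m^{P_x}$ is a line, so $H^1(T;V_m)$ has dimension two by duality and Euler characteristic. Consider the forms $\omega=\omega_{e_1}$ and $\omega'=e_1^{2m}d\bar z$, and the pairing $[\alpha,\beta]=\int_T(\alpha\wedge\beta)$. We have $[\omega,\omega]=[\omega',\omega']=0$ and $[\omega',\omega]=2iA_x$. So $\omega,\omega'$ give a basis of $H^1(T;V_m)$.

Let $\eta=\sum_{y\in s\setminus\{x\}}\omega_{w_y}$. Unfolding expresses $[\eta,\omega]$ and $[\eta,\omega']$ as absolutely convergent sums, over $y\in P_x\backslash(s\setminus\{x\})$, of integrals over the plane $h=1$. In each integral we may translate so that $w_y=\langle w_x,w_y\rangle e_2$. On this plane,
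\[
\omega_{e_2}=-(e_1+\zeta e_2)^{2m}d\zeta,\qquad\zeta=\frac{\bar z}{1+|z|^2}.
\]
Therefore $\int_\CC(\omega_{e_2}\wedge\omega')=-\int_\CC\zeta^{2m}d\zeta\wedge d\bar z=0$ by rotational symmetry, and
\[
\int_\CC(\omega_{e_2}\wedge\omega)=-\int_\CC(1-z\zeta)^{2m}d\zeta\wedge dz=-\int_\CC\frac{d\bar z\wedge dz}{(1+|z|^2)^{2m+2}}=-\frac{2\pi i}{2m+1}.
\]
It follows that $E_s|_T=\delta_{st}[\omega]+b[\omega']$ for some $b$, and that $b=-\pi S_m(t,s)/((2m+1)A_x)$ when $t\ne s$.

The cocycle of $\omega'$ is $\overline{z_x}\,w_x^{2m}$, which proves (2). Pairing with $w_x^{2m}$ kills this cocycle and all coboundaries of $P_x$, and sends the cocycle of $\omega$ to $z_x$. This proves (1). By (1) the classes $E_s$ are independent, and by \ref{F1} they form a basis.
\end{proof}

\subsection{The $p$-adic form}

Let $p$ be an odd prime. Suppose $\rho:G\to\SL_2(\Z_p)$ is geometric on $\Gamma$ with respect to an embedding $\iota:\Q_p\to\CC$, which we suppress from the notation. Then $\rho(G_x)$ fixes a vector of $\Q_p^2$ up to sign, for every $x\in\Om_\Gamma$. Choose such vectors $w_x$ equivariantly, and primitive in $\Z_p^2$. Formula \eqref{z} defines $z_x:G_x\to\Q_p$. We now take $V_m$ over $\Q_p$.

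\begin{definition}
An element of $G_1$ is \emph{$\Gamma$-peripheral at $x\in\Om_\Gamma$} if it topologically generates a pro-$p$ group and fixes a point of $\Om^1_\Gamma$ above $x$.
\end{definition}

For $U$ open in $G$ and distinct $s,t\in U\backslash\Om_\Gamma$, we write $S^\Gamma_m(t,s)$ for the sum $S_m$ attached to the lattice $\Gamma_U$.

\begin{corollary}\label{padic}
Let $U$ be open in $G$, $s\in U\backslash\Om_\Gamma$ and $m\ge2$. There is a unique class $E_s=[c]\in H^1(\tU;V_m)$ such that
\begin{equation}\label{first}
(c(g),w_x^{2m})=\delta_{s,Ux}\,z_x(g)\quad\text{whenever $g\in\tU$ is $\Gamma$-peripheral at $x$.}
\end{equation}
If moreover $g\ne1$, $\rho(g)=1$ and $Ux\neq s$, then
\begin{equation}\label{second}
c(g)=\frac{C}{2m+1}\,S^\Gamma_m(Ux,s)\,w_x^{2m},
\end{equation}
where $C\in\CC^\times$ does not depend on $m$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{eis} to $\Gamma_U$. By part (1), the basis $(E_s)$ is dual to linear forms defined over $\Q_p$. So it is defined over $\Q_p$, and it extends to $\tU$ by Lemma~\ref{extend}. Every $\tU$-orbit in $\Om^1_\Gamma$ meets $\Omega_\Gamma$, and
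\[
c(ugu^{-1})=u\,c(g)+(1-ugu^{-1})\,c(u).
\]
Hence it suffices to prove both formulas when $x\in\Omega_\Gamma$ and $g$ lies in the pro-$p$ part $P\otimes\Z_p$ of the closure of $P=P_x\cap\Gamma_U$. Formula \eqref{first} follows by continuity. It determines the class, since $z_x$ is non-zero on $P\otimes\Z_p$.

The identity in Proposition~\ref{eis}(2), including its coboundary term, is a $\CC$-linear relation between $\Q_p$-rational cocycles on $P$. So it persists on $P\otimes\Z_p$, with $\overline{z_x}$ replaced by its $\Z_p$-linear extension $\psi$. Coboundaries vanish at $g$ because $\rho(g)=1$. Finally $z_x,\psi$ form a basis of $\Hom(P,\CC)$ and $z_x(g)=0$, so $\psi(g)\ne0$. This gives \eqref{second}.
\end{proof}

\section{Detection of the peripheral structure}\label{S5}

\subsection{Matching the cusps}

Fix a good prime $p$ and its tower.

\begin{lemma}\label{count}
The manifold $N$ is cusped. An element of $G_1$ fixes a point of $\Om^1_\Gamma$ if and only if it fixes a point of $\Om^1_\Delta$.
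\end{lemma}

\begin{proof}
Let $G$ act on $V=V_2$ through some $j\rho_N$, and let $U$ be open in $G_1$. By Lemma~\ref{extend} and \ref{F1}, the number of cusps of $N_U$ is
\[
\dim H^1(\Delta_U;V)=\dim H^1(\Gamma_U;V).
\]
Over an algebraically closed field, an abelian subgroup of $\SL_2$ is diagonalisable or unipotent up to sign, so it fixes a non-zero vector of $V$. Hence $\dim H^1(T;V)\ge2$ for each boundary torus $T$ of $M_U$. By Poincar\'e duality, the image of $H^1(M_U;V)$ in $H^1(\partial M_U;V)$ has half the dimension. So $N_U$ has at least as many cusps as $M_U$. By symmetry the numbers are equal.

Now let $U$ be normal. Every subgroup of $G_1/U$ has the same number of orbits on $U\backslash\Om^1_\Gamma$ as on $U\backslash\Om^1_\Delta$. Apply Burnside's formula to cyclic subgroups and induct on their order. It follows that every element has the same number of fixed points on the two sets. The lemma follows by compactness.
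\end{proof}

In particular, Sections~\ref{S3} and~\ref{S4} also apply to $\Delta$.

\begin{proposition}\label{cusps}
There is a $G$-equivariant homeomorphism $\Om_\Gamma\to\Om_\Delta$, $x\mapsto x'$, such that an element of $G_1$ is $\Gamma$-peripheral at $x$ if and only if it is $\Delta$-peripheral at $x'$.
\end{proposition}

\begin{proof}
Let $\tilde x\in\Om^1_\Gamma$ lie above $x$, and let $L\cong\Z_p^2$ be the pro-$p$ part of its stabiliser. By Lemma~\ref{count}, each element of $L$ is $\Delta$-peripheral at some point. Let $g,h\in L\setminus\{1\}$ be $\Delta$-peripheral at $x'$ and $x''$ respectively. We claim that $x'=x''$.

Under $\rho_N$, a cusp group $P$ of $\Delta$ embeds in $E$ by its translations. So $P\otimes\Z_p$ embeds in $E\otimes\Q_p=\prod_j\Q_p$. Thus $j_1\rho_N(g)\neq1$ and $j_2\rho_N(h)\ne1$ for some $j_1,j_2$. One of $g,h,gh$ is non-trivial under both representations. Comparing $g$ and $h$ with that element, we may assume $j_1=j_2$. Put $\rho=j_1\rho_N$.

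Now $\rho(g)$ and $\rho(h)$ are commuting non-trivial unipotent matrices. They fix a common vector $w$, proportional to $w_{x'}$ and $w_{x''}$. Let $V'$ and $V''$ be the subspaces of $V=V_2$ consisting of the multiples of $w$ and $w^2$. Then $V'$ is the orthogonal complement of $w^4$. Both $g-1$ and $h-1$ induce isomorphisms $V/V'\to V'/V''$.

Let $U$ be open and normal in $G$. Replace $g,h$ by $p$-power powers lying in $\tU$. Let $c$ represent the class $E_{Ux'}$ for $\Delta$. By \eqref{first}, $c(g)\notin V'$. Since $g$ and $h$ commute, $(g-1)c(h)=(h-1)c(g)$, so $c(h)\notin V'$. By \eqref{first} again, $Ux''=Ux'$. As $U$ is arbitrary, the claim follows.

Two choices of $\tilde x$ differ by an element of $\ker(G_1\to G)$, which acts trivially on $\Om_\Delta$. So $x'$ depends only on $x$. The map $x\mapsto x'$ is equivariant, hence continuous. Exchanging $\Gamma$ and $\Delta$ gives its inverse.
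\end{proof}

Once a good prime is fixed, we write $\Om$ for both spaces and say simply ``peripheral''. We shall not need to compare these identifications for different primes.

\subsection{Matching the boundary tori}

For the rest of this section the good prime is called $\ell$, and $G_1,G_2$ refer to the $\ell$-tower.

\begin{lemma}\label{H2}
Let $U$ be open in $G$, and let $W$ be a $U$-module which is finitely generated over $\Z_\ell$.
\begin{enumerate}
\item The groups $H_2(\Gamma_U;W)$ and $H_2(\Delta_U;W)$ inject into $H_2(\tU;W)$, with the same image.
\item The map $H^3(G;\F_\ell)\to H^3(G_1;\F_\ell)$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R=\Z_\ell[[G]]$. Let $C$ be the chain complex, with coefficients in $R$, of a two-dimensional spine of $M$. We first show that $H_2(C)=0$, following Calegari--Emerton \cite{CE09}.

The group $G$ is the inverse limit of its images $H$ in the groups $G/U'\times\SL_2(\Z_\ell)$, where $U'$ is open and normal and the second map is a fixed $j\rho_M$. Each $H$ is $\ell$-adic analytic and contains $\Gamma$. Let $H'$ be a uniform open subgroup, so that $\Z_\ell[[H']]$ is a Noetherian domain. By Harris's theorem \cite[Theorems 1.1 and 2.1]{BLLS14}, the rank of $H_2(M;\Z_\ell[[H]])$ over this ring is $[H:H']$ times the limit of the normalised second Betti numbers in the congruence tower of $H$. By \cite{Luc94} this limit is the second $L^2$-Betti number of $M$, which is zero \cite{LL95}. A submodule of a free module with rank zero vanishes. So $H_2(M;\Z_\ell[[H]])=0$, and passing to the limit gives $H_2(C)=0$.

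Take a projective resolution of $\Z_\ell$ over $\Z_\ell[[G_1]]$, and let $D$ be its completed tensor product with $R$. Then $H_*(D)=H_*(A;\Z_\ell)$, where $A=\ker(G_1\to G)=H_1(C)$. The natural map $C\to D$ is an isomorphism on $H_0$ and $H_1$. So its composite with the truncation $D\to\tau_{\le1}D$ is a quasi-isomorphism. Since $C$ and $D$ are non-negatively graded complexes of projectives, $C\to D$ has a left homotopy inverse compatible with the augmentations.

Consequently $H_*(\Gamma;-)\to H_*(G_1;-)$ is injective on all profinite $R$-modules. Shapiro's lemma gives the injectivity in (1). Moreover $H_3(G_1;\F_\ell)\to H_3(G;\F_\ell)$ factors through $H_3(\Gamma;\F_\ell)=0$, which gives (2) by duality.

It remains to compare the images, and by passing to limits we may take $W$ finite. A class in $H^2(\tU;W^\vee)$ is given by an extension of a finite quotient of $\tU$, with kernel the Pontryagin dual $W^\vee$. It vanishes on $\Gamma_U$ exactly when $\Gamma_U$ lifts to this extension. By Lemma~\ref{extend}(1), such a lift extends to the preimage of $U$ in $G_2$, so it gives a lift of $\Delta_U$. By symmetry, the two images have the same annihilator.
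\end{proof}

For $U$ open in $G$ and $s\in U\backslash\Om$, let $\tau^\Gamma_s,\tau^\Delta_s\in H_2(\tU;\F_\ell)$ be the classes of the corresponding oriented boundary tori of $M_U$ and $N_U$.

\begin{proposition}\label{tori}
There is $\mu\in\F_\ell^\times$ such that $\tau^\Gamma_s=\mu\,\tau^\Delta_s$ for all $U$ and $s$.
\end{proposition}

\begin{proof}
For $x\in\Om$, the boundary orientations of $M$ and $N$ give two generators of $H_2(G_x;\Z_\ell)\cong\Z_\ell$. Their ratio $\mu_x\in\Z_\ell^\times$ depends only on the orbit $Gx$, and is unchanged on passing to open subgroups of $G_x$. For $s=Ux$ we also call it $\mu_s$.

Let $\rho=j\rho_N:G\to\SL_2(\Z_\ell)$ and $W=\mathrm{Sym}^4\Z_\ell^2\subset V_2$. Suppose first that $\rho(U)$ is trivial modulo $\ell$. For $s=Ux$, tensoring the two tori with $w_x^4$ gives classes $t_s^\Gamma,t^\Delta_s\in H_2(\tU;W)$. For each cusp $r$ of $N_U$, let $E_r=[c]\in H^1(\tU;V_2)$ be the Eisenstein class for $\Delta$. By Poincar\'e duality there is $\theta_r\in H^1(N_U;\Z)$ which is non-zero on that cusp. We regard it as a homomorphism $\tU\to\Z_\ell$.

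The stabiliser in $\tU$ of a point above $x$, in either $\Om^1_\Gamma$ or $\Om^1_\Delta$, maps isomorphically onto $U_x$. In this way $g\mapsto(c(g),w_x^4)$ and $\theta_r$ define homomorphisms $U_x\to\Q_\ell$. They do not depend on the chosen point. Indeed, they are determined on pro-$\ell$ elements. The first is then $\delta_{rs}z_x$ by \eqref{first}. For the second, Proposition~\ref{cusps} shows that any two of these lifts of a pro-$\ell$ element are conjugate under $\ker(G_1\to G)$. Therefore
\[
\langle E_r\cup\theta_r,t_s^\Gamma\rangle=\mu_s\langle E_r\cup\theta_r,t^\Delta_s\rangle .
\]
The right side vanishes for $r\ne s$. It is non-zero for $r=s$: on the discrete cusp group, $z_x$ is injective, while $\theta_r$ is non-zero and not injective.

By \ref{F1} and Euler characteristic, the rank of $H_2(\Delta_U;W)$ is the number of cusps. This module is torsion-free, as $N_U$ has a two-dimensional spine. So the classes $E_r\cup\theta_r$ separate its elements. Lemma~\ref{H2}(1) now gives $t^\Gamma_s=\mu_st_s^\Delta$. Apply a linear map $W\to\F_\ell$ sending $w_x^4$ to $1$; any such map is $U$-invariant. We obtain $\tau^\Gamma_s=\mu_s\tau^\Delta_s$.

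For general $U$, choose an open $U'\le U$ as above. Transfer sends a boundary torus to the sum of the tori above it, so it kills $\tau^\Gamma_s-\mu_s\tau^\Delta_s$. This class lies in $H_2(\Delta_U;\F_\ell)$. Transfer is injective there, because it is injective on the $2$-chains of a spine. So the class is zero.

Finally take $U=G$. Then $\sum_s\mu_s\tau_s^\Delta=\sum_s\tau_s^\Gamma=0$ in $H_2(N;\F_\ell)$. The kernel of $H_2(\partial N;\F_\ell)\to H_2(N;\F_\ell)$ is spanned by $[\partial N]$, so all $\mu_s$ agree modulo $\ell$.
\end{proof}

\subsection{Matching the fundamental classes}

Let $r:G\to Q$ be a homomorphism to a finite group such that every $r(G_x)$ has order prime to $\ell$. These subgroups are $\F_\ell$-acyclic, so the third homology of $Q$ relative to them equals $H_3(Q;\F_\ell)$. The relative fundamental classes therefore have images $[M]_r,[N]_r\in H_3(Q;\F_\ell)$.

\begin{corollary}\label{fund}
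For every such $r$, we have $[M]_r=\mu[N]_r$.
\end{corollary}

\begin{proof}
Choose representatives $x_i\in\Omega_\Gamma$ of the cusps of $M$. By density, we can choose representatives of the cusps of $N$ in the sets $(\ker r)x_i$. Put $Q_i=r(G_{x_i})$, $U_i=r^{-1}(Q_i)$ and $s_i=U_ix_i$.

Let $\kappa$ be an $\F_\ell$-valued $3$-cocycle on $Q$. Write $\kappa|_{Q_i}=d\eta_i$. By Lemma~\ref{H2}(2), $r^*\kappa=d\eta$ for a continuous cochain $\eta$ on $G_1$. Then $\eta-r^*\eta_i$ is a $2$-cocycle on $\tU_i$. Evaluating on relative fundamental cycles gives
\[
\langle\kappa,[M]_r\rangle=\sum_i\langle\eta-r^*\eta_i,\tau^\Gamma_{s_i}\rangle,\qquad
\langle\kappa,[N]_r\rangle=\sum_i\langle\eta-r^*\eta_i,\tau^\Delta_{s_i}\rangle .
\]
Now apply Proposition~\ref{tori}.
\end{proof}

\section{Detection of the holonomy}\label{S6}

\begin{proposition}\label{holonomy}
There are a good prime $p$, a representation $\rho:G\to\SL_2(\Z_p)$ and an embedding $\iota:\Q_p\to\CC$ such that $\iota\rho$ is geometric on both $\Gamma$ and $\Delta$.
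\end{proposition}

\subsection{Transporting the holonomy}

\begin{lemma}\label{transport}
Let $p$ be good, and let $\rho:G\to\SL_2(\Z_p)$ extend $j\rho_N$. Then $\rho|_\Gamma$ is conjugate under $\mathrm{GL}_2(\Z_p)$ to $j\sigma$ for some $\sigma\in\mathcal R_\Gamma$.
\end{lemma}

\begin{proof}
Use the $p$-tower. By Lemma~\ref{count}, the peripheral traces of $\rho|_\Gamma$ are $\pm2$. Let $c:\Gamma\to\mathfrak{sl}_2(\Q_p)$ be a cocycle with $\tr(c(g)\rho(g))=0$ on all peripheral subgroups, and extend it to $G_1$. The function $\tr(c(g)\rho(g))$ is a continuous class function. By Lemma~\ref{count}, it vanishes on the peripheral subgroups of $\Delta$. By \ref{F2}, $c$ is a coboundary on $\Delta$, hence on $G_1$ and on $\Gamma$.

So $\iota\rho|_\Gamma$ is rigid, and is conjugate to some $\sigma\in\mathcal R_\Gamma$. The linear equations $h\,j\sigma(\gamma)=\rho(\gamma)h$ then have a solution $h\in M_2(\Z_p)$ which is non-zero modulo $p$. The image of $h$ modulo $p$ is a $G$-invariant subspace. Since $\rho$ is irreducible modulo $p$, the matrix $h$ is invertible.
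\end{proof}

\subsection{Classes in $K_3$}

We use the following standard results; see \cite{Wei13}. The group $K_3(\OO)$ is finitely generated (Quillen) and equals $K_3(E)$ (Soul\'e). For $A=\OO$ or a field, the Hurewicz map $K_3(A)\to H_3(\SL(A);\Z)$ is an isomorphism after inverting $2$. For odd $\ell$ there is a Chern class
\[
K_3(A)/\ell\to H^1_{\text{\'et}}(A;\mu_\ell^{\otimes2}),
\]
natural in $\Z[1/\ell]$-algebras $A$ \cite{Sou79}. It is injective for number fields \cite{Lev89,MS90}. Put $K=K_3(\OO)\otimes\Z[1/n_0]$.

\begin{lemma}\label{cheb}
Let $\ell\nmid n_0$ be prime. Given fewer than $\ell$ non-zero elements of $K/\ell K$, there is a prime $\mathfrak p$ of $\OO$, above a good prime $p\ne\ell$, such that none of them vanishes in $K_3(\OO/\mathfrak p)/\ell$.
\end{lemma}

\begin{proof}
The degree $[E(\mu_\ell):E]$ is prime to $\ell$. So the Chern classes restrict to non-zero homomorphisms $\Gal(\overline E/E(\mu_\ell))\to\Z/\ell$. Fewer than $\ell$ subgroups of index $\ell$ cannot cover a group. By Chebotarev's theorem, infinitely many degree-one primes of $E(\mu_\ell)$ have Frobenius outside all the kernels. By naturality of the Chern class, almost any prime $\mathfrak p$ below these will do.
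\end{proof}

We now attach to each $\sigma\in\mathcal R_\Gamma\sqcup\mathcal R_\Delta$ a class $\beta(\sigma)\in K$. This is a form of the Bloch invariant \cite{NY99}. We give the construction because we need to reduce it modulo primes.

Let $B=(\{\pm1\}\times\OO)\rtimes\Z$ be the subgroup of $\SL_2(\OO)$ generated by $-1$, the upper unipotent matrices and $\diag(2,\frac12)$. The last matrix acts on $H_i(\OO;\Z[1/n_0])=\bigwedge^i\OO$ by $4^i$, and $4^i-1$ is invertible for $i=1,2,3$. The Wang sequence gives $H_i(B;\Z[1/n_0])=0$ for $i=2,3$. Since $\OO$ is a principal ideal domain, $\sigma$ maps each peripheral subgroup into a conjugate of $B$. Choose these conjugates and cap off the boundary tori inside them. The relative fundamental class then gives an element of $H_3(\SL_2(\OO);\Z[1/n_0])$. Let $\beta(\sigma)$ be its image in $K$.

The classes have two properties, which we state for $\sigma\in\mathcal R_\Gamma$.

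\emph{Volume.} The volume class of $\SL_2(\CC)$ is represented by the volume of the ideal simplex $(g_0\infty,\dots,g_3\infty)$. This cocycle vanishes on $B$, and its class extends to $\SL(\CC)$ as a multiple of the Borel class. Hence there is a homomorphism $\Vol:K\to\mathbb R$ sending $\beta(\sigma)$ to the volume of the representation $\sigma$. By volume rigidity \cite[Theorem 1.1]{BBI13},
\begin{equation}\label{volrig}
|\Vol\beta(\sigma)|\le\Vol(M),\quad\text{with equality exactly when $\sigma$ is geometric.}
\end{equation}

\emph{Reduction.} Let $\mathfrak p$ lie above a good prime $p\neq\ell$, where $\ell$ is good. Let $r:G\to\SL_2(\F_p)$ extend the reduction of $\sigma$. Then $\beta(\sigma)$ and $[M]_r$ have the same image in $H_3(\SL(\F_p);\F_\ell)$, a group which contains $K_3(\F_p)/\ell$. Indeed, the reduction of $B$ factors through $(\{\pm1\}\times\F_p)\rtimes\Z$. This group contains both the caps used for $\beta(\sigma)$ and those used for $[M]_r$, and its third homology with coefficients in $\F_\ell$ is zero.

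\subsection{Comparing volumes}

\begin{proof}[Proof of Proposition~\ref{holonomy}]
Put $b_M=\beta(\rho_M)$ and $b_N=\beta(\rho_N)$. They have non-zero volume, so they are not torsion. Let $\Sigma$ be the finite set of rational numbers $q$ such that some $\beta(\sigma)$ equals $qb_M$ or $qb_N$ in $K\otimes\Q$. As $K$ is a finitely generated $\Z[1/n_0]$-module, every sufficiently large good prime $\ell$ satisfies the following.
\begin{enumerate}[label=(\alph*)]
\item $\ell>|\mathcal R_\Gamma|+|\mathcal R_\Delta|$, and the elements of $\Sigma$ are $\ell$-integral.
\item If $b\in\{b_M,b_N\}$ and $\beta(\sigma)=ab$ in $K/\ell K$ with $a\in\F_\ell$, then $\beta(\sigma)=qb$ in $K\otimes\Q$ for some $q\in\Sigma$ congruent to $a$.
\item If $q,q'\in\Sigma$ and $qq'\equiv1\pmod\ell$, then $qq'=1$.
\end{enumerate}
Fix such an $\ell$, and let $\mu\in\F_\ell^\times$ be given by Proposition~\ref{tori}.

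Apply Lemma~\ref{cheb} to the non-zero elements among
\[
\beta(\sigma)-\mu b_N\in K/\ell K\qquad(\sigma\in\mathcal R_\Gamma).
\]
We obtain a prime $\mathfrak p$, corresponding to an embedding $j:\OO\to\Z_p$. Let $\rho$ extend $j\rho_N$, and let $\sigma$ be given by Lemma~\ref{transport}. The reduction $r$ of $\rho$ maps cusp stabilisers to groups of order dividing $2p$. By Corollary~\ref{fund}, $[M]_r=\mu[N]_r$. Since $\mathrm{GL}_2(\F_p)$ acts trivially on the homology of $\SL(\F_p)$, the class $\beta(\sigma)-\mu b_N$ vanishes in $K_3(\F_p)/\ell$. By the choice of $\mathfrak p$, it vanishes in $K/\ell K$. By (b), $\beta(\sigma)=qb_N$ in $K\otimes\Q$, with $q\equiv\mu$.

Exchange $M$ and $N$, keeping the same $\ell$. We obtain $\sigma'\in\mathcal R_\Delta$ with $\beta(\sigma')=q'b_M$ and $q'\equiv\mu^{-1}$. By (c), $qq'=1$. Now \eqref{volrig} gives
\[
|q|\Vol(N)\le\Vol(M),\qquad|q|^{-1}\Vol(M)\le\Vol(N).
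\]
Both are therefore equalities, so $\sigma$ is geometric. Thus $\iota\rho$ is geometric on $\Gamma$, and on $\Delta$ it equals $\rho_N$.
\end{proof}

\section{Rigidity and its limits}\label{S7}

\subsection{Matching pairs of cusps}

\begin{lemma}\label{powers}
Let $(a_i)$ and $(b_j)$ be families of non-zero complex numbers with $\sum|a_i|^3$ and $\sum|b_j|^3$ finite. Suppose there is $C\neq0$ such that $\sum a_i^k=C\sum b_j^k$ for all $k\ge3$. Then the two families have the same set of values.
\end{lemma}

\begin{proof}
The function $\sum a_i^3/(1-a_iz)$ is meromorphic on $\CC$, and its poles are exactly the points $1/a_i$. It has the same Taylor series at $0$ as $C\sum b_j^3/(1-b_jz)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $p,\rho,\iota$ from Proposition~\ref{holonomy}. Use the $p$-tower, and identify $\Om_\Gamma=\Om_\Delta=\Om$ by Proposition~\ref{cusps}. Choose one decoration $(w_x)_{x\in\Om}$ for both groups. We show that $\mathcal E_\Gamma=\mathcal E_\Delta$. Both sets contain the diagonal.

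Let $x,y\in\Omega_\Gamma$ be distinct. Let $U$ be an open normal subgroup of $G$ for which $t=Ux$ and $s=Uy$ are distinct. Condition \eqref{first} is the same for $\Gamma$ and $\Delta$. So, for every $m\ge2$, the two groups define the same class $E_s\in H^1(\tU;V_m)$.

The map $z_x$ from the pro-$p$ part $\Z_p^2$ of $U_x$ to $\Q_p$ has non-trivial kernel. Hence some $g\in\tU\setminus\{1\}$ is peripheral at $x$ and has $\rho(g)=1$. Evaluate $E_s$ at $g$ by \eqref{second}, once for each group. We get a constant $C\neq0$ with
\[
S^\Gamma_m(t,s)=C\,S_m^\Delta(t,s)\qquad\text{for all }m\ge2 .
\]
By Lemma~\ref{powers}, there are $x'\in t\cap\Omega_\Delta$ and $y'\in s\cap\Omega_\Delta$ with
\begin{equation}\label{same}
\langle w_{x'},w_{y'}\rangle^2=\langle w_x,w_y\rangle^2 .
\end{equation}
The pairs in $\Omega_\Delta\times\Omega_\Delta$ satisfying \eqref{same} form finitely many $\Delta$-orbits. So their $G$-translates form a compact subset of $\mathcal E_\Delta$, which does not depend on $U$. We have shown that it meets every small neighbourhood $Ux\times Uy$ of $(x,y)$. Hence $(x,y)\in\mathcal E_\Delta$. By symmetry, $\mathcal E_\Gamma=\mathcal E_\Delta$.

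Now write $(x,y)=h(x',y')$ with $h\in G$ and $x',y'\in\Omega_\Delta$. Corollary~\ref{recover}(2) gives $\Omega_\Gamma=h\Omega_\Delta$. Corollary~\ref{recover}(3) then gives $\Gamma=h\Delta h^{-1}$.
\end{proof}

This completes the proofs of Theorems~\ref{A} and~\ref{B}.

\subsection{Finitely many simple groups do not suffice}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $n\geq1$ be a common multiple of the orders of the groups in $\mathcal T$. Consider the Kinoshita--Terasaka knots $K_{r,n}$ with $r\ge2$ \cite{KT57}. They have trivial Alexander polynomial. The knot $K_{r,n}$ is obtained from the unknot $K_{r,0}$ by $n$ full twists of two oppositely oriented strands, that is, by $\pm1/n$ surgery on a circle $J$ of linking number zero. It has genus $r$ \cite{Gab86}, so these knots are non-trivial and pairwise distinct. They are arborescent and are not torus knots, so they are hyperbolic \cite{FG09}.

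Let $Q$ be a finite quotient of the knot group whose non-abelian composition factors lie in $\mathcal T$. Its commutator subgroup $Q'$ is perfect, because the Alexander polynomial is trivial. Suppose $Q'\ne1$, and let $R$ be the intersection of the maximal normal subgroups of $Q'$. Then $R$ is normal in $Q$, and $Q'/R$ is a non-trivial product of groups in $\mathcal T$. So its exponent divides $n$.

The longitude $\lambda$ of $J$ maps into $Q'$. The surgery relation identifies the meridian of $J$ with $\lambda^{\mp n}$, so this meridian is trivial in $Q/R$. Hence $Q/R$ is a quotient of $\pi_1(S^3\setminus K_{r,0})\cong\Z$, which is a contradiction. Thus $Q$ is abelian, and therefore cyclic.
\end{proof}

\end{document}
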